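# The based rings of two-sided cells in affine Weyl groups: where Lusztig's conjecture holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simply connected simple complex group we determine the two-sided cells whose based ring has the form conjectured by Lusztig. The conjecture fails for explicit infinite families of unipotent classes in symplectic and spin groups, and for exactly fifteen classes in exceptional groups.

Let $G$ be a simply connected simple group over $\mathbb C$, and let $c$ be a two-sided cell of the extended affine Weyl group attached to $G$. Let $u$ lie in the corresponding unipotent class, and let $F$ be a maximal reductive subgroup of its centralizer. Lusztig [L3, 10.5] conjectured that the based ring $J_c$ is $K_F(Y\times Y)$ for some finite $F$-set $Y$. Qiu and Xi [QX], and independently Bezrukavnikov, Dawydiak and Dobrovolska [BDD], disproved this for the class $(2,2,2)$ in $Sp_6$. Here we decide the conjecture for all $G$ and all $c$.

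For $G=Sp_{2n}$ (resp. $Spin_n$), let $k$ be the number of Jordan blocks of $u$ of even (resp. odd) size. Let $m$ be the largest multiplicity of a size among these blocks.

**Theorem A.** *Lusztig's conjecture for $J_c$ is false in the following cases and true in all others.*

(a) *$G=Sp_{2n}$, $k\ge3$ and $m\ge2$.*

(b) *$G=Spin_n$, $k\ge5$, and $k-m\ge2$ ($n$ odd) or $k-m\ge3$ ($n$ even), unless the odd block sizes are $p,p,q,q,r,r$ with $p>q>r$.*

(c) *$G$ is exceptional and the Bala–Carter label of $u$ is in this table.*

| $G$ | classes |
|---|---|
| $F_4$ | $A_1+\tilde A_1,\ B_3$ |
| $E_7$ | $A_2+2A_1,\ A_3+A_2+A_1,\ D_5(a_1)+A_1$ |
| $E_8$ | the three labels listed for $E_7$, and $A_3+A_2,\ A_4+2A_1,\ D_4(a_1)+A_2,\ A_4+A_2,\ A_6,\ D_5+A_2,\ D_7(a_1)$ |

So the conjecture holds for every cell exactly when $G$ is $SL_n$, $Sp_4$, $Spin_7$, $Spin_8$, $Spin_{10}$, $G_2$ or $E_6$.

One also expects $Y$ to be a discrete model of the Springer fibre $\mathcal B_u$, namely the canonical set $Y_u$ of 1.4 (see [L4, 0.3]).

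**Theorem B.** *Suppose the conjecture is true for $c$. Except when $G=Sp_{2n}$, $k\ge3$ and $m=1$, one can take $Y=Y_u$, and*
$$\mathbb C[Y^t]\cong H_*(\mathcal B_u^t)\quad\text{as } Z_F(t)\text{-modules, for all semisimple } t\in F.\tag{1}$$
*In the excepted case no finite $F$-set satisfies (1).*

Section 1 contains preliminaries. Section 2 describes Springer fibres of classical groups in terms of Clifford algebras. Section 3 proves the theorems for symplectic and spin groups, and Section 4 proves them for the remaining groups.

Bezrukavnikov and Ostrik [BO] proved the conjecture with central extensions of the stabilizers allowed. We rely on the form of this result due to Bezrukavnikov and Losev [BL]. Among the known positive cases are type $A$ (Xi [X]) and the minimal class (Xie and Zhou [XZ]).

The closest earlier work is that of Hoang [H], who determined $Y_u$ with its central extensions for symplectic partitions with at most four rows. He uses the forgetful map in equivariant $K$-theory, fixed loci of commuting pairs, and constraints from the Springer correspondence, all of which appear below. A nontrivial extension does not by itself refute the conjecture, as Theorem B shows.

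## 1. Based rings and algebras with a group action

Groups and representations are algebraic over $\mathbb C$. Reductive groups may be disconnected.

**1.1. Lusztig's conjecture.** Write $u=\exp e$, and take for $F$ the centralizer of an $\mathfrak{sl}_2$-triple $(e,h,f)$. Let $Z$ be the centre of $G$. The ring $J_c$ has the basis $t_w$, $w\in c$. For a finite $F$-set $Y$, the convolution ring $K_F(Y\times Y)$ has the basis of irreducible equivariant bundles.

As in [QX], the conjecture asks for a ring isomorphism $J_c\cong K_F(Y\times Y)$ which matches the bases and turns $t_w\mapsto t_{w^{-1}}$ into transposed duality. Write $x\mapsto x^\vee$ for either involution. The last requirement is automatic, since $x^\vee$ is the only basis element $x'$ for which $xx'$ involves a summand of the unit.

**1.2. $H$-algebras.** Let $H$ be reductive. An *$H$-algebra* is a finite-dimensional semisimple algebra $\Lambda$ with an action of $H$. The stabilizer $H_y$ of a simple module $y$ acts projectively on $y$. This defines a class $\psi_y$ of central extensions of $H_y$ by $\mathbb C^*$. For commuting $s,t\in H_y$, let $\langle s,t\rangle_y$ be the commutator of their lifts. Call $\Lambda$ *linear* if every $\psi_y$ is trivial.

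Write $K_H(\Lambda)$ for the Grothendieck group of equivariant modules. The $H$-algebras form an additive category $\mathsf C_H$, with $\operatorname{Hom}(\Lambda,\Lambda')=K_H(\Lambda'\otimes\Lambda^{op})$ and composition given by tensor product. An irreducible bimodule is given by an orbit of pairs $(y,y')$ and an irreducible projective representation of $H_y\cap H_{y'}$ of class $\psi_y\psi_{y'}^{-1}$. If $\Lambda$ is linear and $Y$ is its set of simple modules, then $\operatorname{End}(\Lambda)=K_H(Y\times Y)$.

Equivariantly Morita equivalent algebras are isomorphic in $\mathsf C_H$; we write $\Lambda\simeq\Lambda'$. We call $\Lambda$ a *retract* of $\Lambda'$ if $1_\Lambda$ factors through $\Lambda'$. This relation survives restriction along any $H'\to H$.

(a) *If $\psi$ is the class of a projective representation of dimension $n$, or is trivial on a subgroup of index $n$, then $\psi^n=1$.*

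Take determinants, after inducing in the second case.

(b) *A retract of a linear algebra is linear.*

If $\Lambda$ is linear, the forgetful map $K_{H'}(\Lambda)\to K(\Lambda)^{H'}$ is onto for every subgroup $H'$ of finite index. The converse follows from (a) on taking $H'=H_y$. This surjectivity passes to retracts.

(c) *Let $H/H^\circ$ be a 2-group, and let $\Lambda$ be a retract of $\Lambda'$. For each simple $\Lambda$-module $y$ there is a simple $\Lambda'$-module $y'$ such that $H_y=H_{y'}$ and $\psi_y\psi_{y'}^{-1}$ has odd order.*

We may assume that $\Lambda$ has one orbit of simple modules. A bimodule between two orbits has a matrix of multiplicities with constant row sum, and row sums are multiplicative. Write $1_\Lambda=\sum\pm g_jf_j$ with $f_j,g_j$ irreducible. For some $j$ both row sums are odd. The row sum of $(y,y',E)$ is $[H_y:H_y\cap H_{y'}]\dim E$. So $f_j$ gives $H_y\subset H_{y'}$ with $\dim E$ odd, and $g_j$ forces $H_y=H_{y'}$. Now apply (a).

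**1.3. Functors.** For an $H$-variety $X$, let $K_H(X;\Lambda)$ be the Grothendieck group of equivariant coherent sheaves of $\Lambda$-modules. We have additive functors on $\mathsf C_H$,
$$\mathcal K_X=K_H(X;-),\qquad \mathcal K_\Lambda=K_H(\Lambda\otimes-).$$
A functor is *generated* by a family of algebras $\Lambda_j$ if it is a quotient of a direct sum of functors $\mathcal K_{\Lambda_j}$.

Each $\mathcal K_\Lambda$ is representable, hence projective. So being generated by a given family passes to quotients and extensions. Moreover, if $\mathcal K_\Lambda$ is so generated, then $\Lambda$ is a retract of a finite product of the $\Lambda_j$.

By Hilbert's syzygy theorem, $\mathcal K_X$ is generated by $\mathbb C$ when $X$ is the projective space of a representation. If $Q$ is the quadric in an orthogonal representation $U$ of dimension $d\ge2$, then
$$\mathcal K_Q\cong\mathcal K_{\mathbb C}^{\,d-2}\oplus\mathcal K_{Cl_0(U)},\tag{2}$$
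where $Cl_0(U)$ is the even Clifford algebra. This is the decomposition of Swan [Sw] and Kapranov [K]. It holds equivariantly and with coefficients because the line bundles and the spinor sheaf defining it are $O(U)$-equivariant.

**1.4. The algebra $\Lambda_u$.** Let $\mathcal E$ be the equivariant tilting bundle on the Springer resolution constructed in [BM]. It contains $\mathcal O$ as a summand. Let $\Lambda_u$ be the semisimple quotient of the fibre of $\operatorname{End}\mathcal E$ at $e$, and let $Y_u$ be its set of simple modules.

We tensor each $Z$-isotypic summand of $\mathcal E$ with a representation of the opposite central character. This changes $\Lambda_u$ by a Morita equivalence and makes $Z$ act trivially on it. Thus $\Lambda_u$ is defined for semisimple groups of any isogeny type. We use the following known results.

(a) *For reductive $H\to F$ there is an isomorphism $\mathcal K_{\mathcal B_u}\cong\mathcal K_{\Lambda_u}$, compatible with restriction and conjugation.* This comes from the derived equivalence defined by $\mathcal E$ [BM].

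(b) *There is an isomorphism of based rings $J_c\cong K_F(\Lambda_u\otimes\Lambda_u^{op})$.* See [BL, Proposition 8.25], and also [BDD] and [BKK, §2.5].

(c) *There is a point $y_0\in Y_u$ fixed by $F$ with $\psi_{y_0}=1$.* It corresponds to the summand $\mathcal O$.

We also need a consequence of (a).

(d) *For semisimple $t\in F$, the $Z_F(t)$-module $H_*(\mathcal B_u^t)$ is a sum of lines indexed by $Y_u^t$. The group permutes these lines, and an element $s$ fixing $y$ acts on the line of $y$ by $\langle s,t\rangle_y^{\pm1}$.*

The sign in the exponent is a fixed convention. To prove (d), let $C$ be the closure of $\langle t\rangle$, and specialize $K_C(\mathcal B_u)\cong K_C(\Lambda_u)$ at $t$. On the left, the localization theorem and [DLP] give $H_*(\mathcal B_u^t)$. On the right, orbits not fixed by $t$ contribute nothing, and each fixed point contributes the stated line.

By (b) and (d), *if $\Lambda_u$ is linear over $F$, then the conjecture and (1) hold with $Y=Y_u$.*

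**Lemma 1.5.** *Suppose that $s\in F^\circ$ and $t\in F_y$ commute and $\langle s,t\rangle_y\ne1$, for some $y\in Y_u$. Then the conjecture is false for $c$.*

**Proof.** In a ring $K_F(Y\times Y)$, the bundles on which $F^\circ$ acts trivially span a based subring of finite rank. This subring contains a basis element joining any two summands of the unit.

Suppose $J_c$ has such a subring, and take a basis element $x$ in it joining the orbits of $y_0$ and $y$. Then $x$ is an irreducible projective representation $E$ of $F_y$ of class $\psi_y^{\pm1}$, and
$$xx^\vee=\operatorname{Ind}_{F_y}^F\operatorname{End}E$$
in the representation ring $R(F)$. The powers of this element have only finitely many irreducible constituents, so $F^\circ$ acts trivially on $\operatorname{End}E$. Thus a lift of $s$ is scalar on $E$, contradicting $\langle s,t\rangle_y\neq1$. ∎

## 2. Springer fibres in classical groups

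In this section $\bar G$ is $Sp(V)$ or $SO(V)$, and $\bar F$ is the centralizer of $(e,h,f)$ in $\bar G$.

**2.1. Clifford subalgebras.** Write $V=\bigoplus U_i\otimes V(i)$, where $V(i)$ is the irreducible $\mathfrak{sl}_2$-module of dimension $i$. Each $U_i$ is orthogonal or symplectic. The group $\bar F$ is the product of their isometry groups, intersected with $\bar G$.

Let $U$ be the sum of the orthogonal $U_i$, which we call its *summands*. Thus $\dim U=k$. Choose orthonormal bases $\Omega_i$ of the summands, with union $\Omega$. Let $D\subset\bar F$ be the group of sign changes of $\Omega$. For $S\subset\Omega$, write $d_S$ for the change of signs on $S$, and $\chi_S$ for the character of $D$ given by the product of the signs on $S$.

The subsets of $\Omega$ form an $\mathbb F_2$-space $\mathcal P$. The monomials $x_S$ of the Clifford algebra $Cl(U)$ satisfy
$$x_Sx_T=(-1)^{\theta(S,T)}x_Tx_S,\qquad \theta(S,T)=|S||T|+|S\cap T|.$$
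Orthogonality in $\mathcal P$ refers to the alternating form $\theta$. Let $\mathcal P_{ev}$ and $N_i$ be the spaces of even subsets of $\Omega$ and of $\Omega_i$. Note that $S\perp N_i$ means that $S\cap\Omega_i$ is empty or equal to $\Omega_i$.

For a subspace $M\subset\mathcal P$, let $Cl_M$ be the span of the $x_S$ with $S\in M$. It is a semisimple algebra, isomorphic to its opposite by reversal. Call $M$ *even* if $M\subset\mathcal P_{ev}$. Call $M$ *admissible* if for every summand either $N_i\subset M$ or $N_i\perp M$. In these two cases $SO(U_i)$ acts on $Cl_M$ by inner automorphisms or trivially. So $Cl_M$ is an $\bar F$-algebra when $M$ is admissible.

If $k$ is odd, then in using (a) below we first add to $U$ a one-dimensional summand with trivial action. This makes $\theta$ nondegenerate and $\mathsf A=Cl(U)$ simple.

**Lemma 2.2.**

(a) *$Cl_M\otimes\mathsf A\simeq Cl_{M^\perp}$ over any reductive group of isometries preserving $Cl_M$.*

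(b) *Let $M$ be admissible and $N=N_i$. Then $Cl_M\otimes Cl_N$ is Morita equivalent over $\bar F$ to one or two copies of $Cl_{M+N}$ or of $Cl_{M\cap N^\perp}$.*

(c) *Add a hyperbolic plane $\mathbb H$ to one summand of $U$, possibly a zero summand. There is a surjection $M\mapsto M^-$ from admissible even subspaces for $U\oplus\mathbb H$ to those for $U$ with the following property. Over $SO(\mathbb H)\times\prod O(U_i)$, each of $Cl_M$ and $Cl_{M^-}$ is a retract of copies of the other.*

**Proof.** (a) The centralizer of $Cl_M$ in $\mathsf A$ is $Cl_{M^\perp}$. So the bimodule $\mathsf A$ gives the equivalence.

(b) Suppose $M\perp N$. Multiplication maps $Cl_M\otimes Cl_N$ onto $Cl_{M+N}$, and it is bijective unless $M\cap N=\{\emptyset,\Omega_i\}$. For $R\perp N$ put
$$\sigma(R)=-1\ \text{ if } R\supset\Omega_i,\qquad \sigma(R)=1\ \text{ otherwise}.$$
Twisting the multiplication map by $x_R\mapsto\sigma(R)x_R$ on $Cl_M$ gives a second equivariant surjection. When $\Omega_i\in M\cap N$, the two surjections take opposite scalar values on $x_{\Omega_i}\otimes x_{\Omega_i}$. They then give an isomorphism onto two copies of $Cl_{M+N}$.

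If $N\subset M$, apply this to $M^\perp$ and use (a).

(c) Let $\eta$ be an orthonormal basis of $\mathbb H$, and put $M^-=\{S\cap\Omega:S\in M,\ S\perp\eta\}$. This is admissible and even.

To see surjectivity, suppose $\mathbb H$ is added to $U_i$. If $N_i\subset M^-$, adjoin all even subsets of $\Omega_i\cup\eta$. Otherwise add $\eta$ to those members of $M^-$ that contain $\Omega_i$.

The idempotents $p_\pm=(1\pm\sqrt{-1}\,x_\eta)/2$ are invariant, and $p_\pm Cl_Mp_\pm\cong Cl_{M^-}$. If $\eta\notin M$, then $\eta\perp M$ and $a\mapsto p_+ap_+$ is an isomorphism. If $\eta\in M$, then $p_\pm\in Cl_M$ and $p_++p_-=1$, which gives both retractions. ∎

The next proof adapts the description of Cohen–Macaulay modules on quadrics in [BEH].

**Lemma 2.3.** *Let $x\in\Omega_i$ and $N=N_i$, and let $P$ be the stabilizer of $\ell=\mathbb Cx$ in $\bar F$. Suppose $M$ is admissible for the decomposition in which $U_i$ is split into $\ell$ and its orthogonal complement. Then the functor $K_P(Cl_M\otimes-)$ on $\mathsf C_{\bar F}$ is generated by $Cl_{M+N}$ and $Cl_{M\cap N^\perp}$.*

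**Proof.** Let $N'\subset N$ consist of the sets not containing $x$. Either $N'\perp M$ or $N'\subset M$. By Lemma 2.2(a) we may replace $M$ by $M^\perp$, which exchanges these alternatives and also the two algebras in the conclusion. So assume $N'\perp M$.

The orbit $\bar F\ell$ is open in $\mathbb P(U_i)$. If $N\perp M$, the result therefore follows from 1.3. Otherwise $M_0=M\cap N^\perp$ has index 2 in $M$, and the other coset is $\{x\}+T+M_0$ with $T\perp N$.

**Step 1. A graded algebra.** Put $E_0=Cl_{M_0}$ and $E_1=E_0x_T$. Both are $\bar F$-stable, by the argument of 2.1. Let $\mathsf S=\mathbb C[U_i]$, and let $\mathbf v=\sum_{b\in\Omega_i}\xi_b\otimes b$ be the tautological vector in $\mathsf S\otimes Cl(U)$. It has degree 1, and $q=\mathbf v^2$ is the quadratic form.

Each monomial of $E_0$ or $E_1$ commutes or anticommutes with $\mathbf v$. Hence
$$\mathcal R=\mathsf SE_0\oplus\mathsf S\mathbf vE_1$$
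is a graded algebra, free over $\mathsf S$. It defines a sheaf of algebras on $\mathbb P(U_i)$ whose fibre at $\ell$ is $Cl_M$. Equivariant modules extend from the open orbit. So $K_P(Cl_M\otimes\Lambda)$ is a quotient of the Grothendieck group of finitely generated graded equivariant $\mathcal R\otimes\Lambda$-modules, naturally in $\Lambda$.

**Step 2. Generators.** We claim that this group is generated by two kinds of modules:

- *induced* modules $\mathcal R\otimes_{E_0}\mathsf E$;
- modules that are $\mathsf S$-free and generated in a single degree.

Taking syzygies with respect to induced modules, we need only consider an $\mathsf S$-free module $\mathcal M$. We use induction on its rank. Put $\bar{\mathcal M}=\mathcal M/\mathsf S_+\mathcal M$.

Suppose $\mathbf vE_1\mathsf E\ne0$ for some simple graded equivariant $E_0\otimes\Lambda$-submodule $\mathsf E\subset\bar{\mathcal M}$, and lift $\mathsf E$ to $\mathcal M$. The bimodule $E_1$ is invertible, so $E_1\otimes_{E_0}\mathsf E$ is simple too. Hence $\mathcal R\otimes_{E_0}\mathsf E\to\mathcal M$ is injective modulo $\mathsf S_+$. It is therefore injective with $\mathsf S$-free cokernel.

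Otherwise $\mathbf vE_1\bar{\mathcal M}=0$. The $\mathsf S$-span of the lowest-degree part of $\mathcal M$ is then an $\mathcal R$-submodule of the second kind, with $\mathsf S$-free quotient. This proves the claim.

**Step 3. Modules of the second kind.** On such a module, $\mathbf vx_T$ acts as $\sum\xi_by_b$, where the $y_b$ are operators on the space of generators. The relations in $\mathcal R$ say exactly that the $y_b$ square, anticommute, and commute with $E_0$ as the elements $bx_T$ do.

Let $\mathcal L$ be the algebra generated by $E_0$ and the $y_b$ with these relations. It carries an action of $\bar F$, since its generating spaces are $E_0$ and $U_i\otimes E_1$. With $d=\dim U_i$ we have $\dim\mathcal L\le2^d|M_0|$. The map $y_b\mapsto bx_T$ sends $\mathcal L$ equivariantly onto $Cl_{M+N}$, which has dimension $2^d|M_0|/|M\cap N|$. So it is an isomorphism if $M\cap N=0$.

Otherwise, since $M\perp N'$, the only nonzero element of $M\cap N$ is $\Omega_i$ ($d$ even) or $\Omega_i\setminus\{x\}$ ($d$ odd). In both cases $\Omega_i=dT+R$ for some $R\in M_0$. Twisting on $E_0$ and $E_1$ by the sign $\sigma$ of Lemma 2.2 gives a second equivariant surjection. The two surjections take opposite scalar values on $(\prod_b y_b)x_R$. Thus $\mathcal L\cong Cl_{M+N}\times Cl_{M+N}$.

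By Step 2 the functor is generated by $E_0$ and $\mathcal L$. ∎

**Theorem 2.4.** *Over $\bar F$, the algebra $\Lambda_u$ is a retract of a product of algebras $Cl_M$ with $M$ admissible and even.*

**Proof.** We use induction on $\dim V$, the case in which the flag variety is a point being trivial. By 1.3 and 1.4(a), it suffices to show that $\mathcal K_{\mathcal B_u}$ is generated by these algebras.

Map an isotropic flag to its first line, as in [Sp, Ch. II]. The centralizer of $e$ has finitely many orbits on the isotropic lines in $\ker e$. Each orbit contains a line $\ell\otimes v_i$, where $\ell$ is a line in some $U_i$ and $v_i$ is a highest weight vector. The fibre over this line is the Springer fibre $\mathcal B_{u'}$ of a smaller classical group.

Equivariant $K$-groups do not change when a group is replaced by a Levi factor. So $\mathcal K_{\mathcal B_u}$ is an iterated extension of quotients of functors $K_P(\mathcal B_{u'};-)$, where $P$ is a Levi factor of the stabilizer of $\ell$ in $\bar F$. By induction and 1.4(a), it suffices to treat the functors $K_P(Cl_{M'}\otimes-)$ with $M'$ admissible and even for $u'$. There are two cases.

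*Case 1. The line $\ell$ is isotropic in $U_i$.* Two blocks of size $i$ become two blocks of size $i-1$. The space $U$ is unchanged, or it gains or loses a hyperbolic plane $\mathbb H$ on which $P$ acts through $SO(\mathbb H)$. By Lemma 2.2(c), we may replace $Cl_{M'}$ by $Cl_M$ with $M$ admissible and even for $u$.

The functor becomes $K_{\bar F}(\bar F\ell;Cl_M\otimes-)$. The orbit $\bar F\ell$ is $\mathbb P(U_i)$, the quadric in it, or a component of that quadric. Now apply 1.3 and Lemma 2.2(b).

*Case 2. The space $U_i$ is orthogonal and $\ell$ is not isotropic.* One block of size $i$ becomes a block of size $i-2$. The line $\ell$ moves from $U_i$ to $U_{i-2}$, or disappears if $i=2$. Thus $M'$ satisfies the hypothesis of Lemma 2.3. The subspaces $M'+N_i$ and $M'\cap N_i^\perp$ are admissible and even for $u$. ∎

An *interval* is a space $U_I=U_a\oplus U_{a+2}\oplus\dots\oplus U_b\subset U$. Write $\Omega_I$ for its basis.

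**Proposition 2.5.** *Let $U_I$ be an interval of dimension at least 2, with $U_I\ne U$ if $\bar G$ is orthogonal. Then $Cl_0(U_I)$ is a retract of $\Lambda_u$ over $\bar F$.*

**Proof.** Let $\gamma$ be the one-parameter subgroup defined by $h$, and let $V=\bigoplus V_j$ be its grading. By [DLP], $\mathcal B_u$ is filtered by closed $\bar F$-stable subsets whose differences are vector bundles over the pieces of the smooth projective variety $\mathcal B_u^\gamma$. The closures of the graphs of the bundle projections give correspondences which split the localization sequences, as in [BKK]. Hence $\mathcal K_{\mathcal B_u}\cong\mathcal K_{\mathcal B_u^\gamma}$.

Let $L$ be the part of $\bigoplus_{i=a,a+2,\dots,b}U_i\otimes V(i)$ in degrees greater than $a$. Each step of a $\gamma$-fixed flag has a degree, and the sequence of degrees is locally constant. Consider the flags in $\mathcal B_u^\gamma$ such that:

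1. the first $\dim L$ steps have the degrees of $L$, in decreasing order;
2. the next $a$ steps have degrees $a-1,a-3,\dots,1-a$;
3. the remaining steps define a Borel subgroup in the Jacobson–Morozov parabolic of the remaining classical group.

For $j=b-1,b-3,\dots,a+1$ we have $L_j=V_j\cap e^{-1}L_{j+2}$. So the first condition forces the flag to pass through $L$. In $L^\perp/L$, the multiplicity space of the blocks of size $a$ is $U_I$. The map $e^{a-1}$ is injective in degree $1-a$. So the second condition forces the next $a$ steps to span $\ell\otimes V(a)$, for an isotropic line $\ell\subset U_I$. The third condition selects one connected component of the remaining fixed locus, the flag variety of a Levi subgroup.

These flags therefore form an open and closed $\bar F$-stable subset $X\subset\mathcal B_u^\gamma$. It has a fibration $p$ over the quadric $Q$ of $U_I$, whose fibres are products of flag varieties. Since $p_*p^*=1$, the functor $\mathcal K_Q$ is a summand of $\mathcal K_X$. Now use (2). ∎

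**2.6. Two consequences.** Keep the hypotheses of Proposition 2.5.

(a) *Let $d_S,d_T\in D$. Suppose $S\cap\Omega_I$ and $T\cap\Omega_I$ are even and $S\cap T\cap\Omega_I$ is odd. Then some $y\in Y_u$ is fixed by $d_S$ and $d_T$, with $\langle d_S,d_T\rangle_y=-1$.*

These two elements act on $Cl_0(U_I)$ by conjugation with anticommuting elements. Apply 1.2(b) to the four-group they generate.

(b) *If $\dim U_I$ is even, the character $\det U_I$ occurs in $H_*(\mathcal B_u)$.*

Indeed, $\bar F$ permutes the two simple $Cl_0(U_I)$-modules through this character.

## 3. The based rings of two-sided cells, I: symplectic and spin groups

**3.1. Symplectic groups.** Here $F=\bar F$.

If $k\le2$, the space $\mathcal P_{ev}$ is isotropic. The algebras $Cl_M$ in Theorem 2.4 are then commutative, so $\Lambda_u$ is linear.

Suppose $k\ge3$ and $m\ge2$. Choose distinct $a_1,a_2,a_3\in\Omega$ with $a_1,a_2$ in the same summand. Then $d_{\{a_1,a_2\}}\in F^\circ$. Apply 2.6(a) to $U_I=U$ and the sets $\{a_1,a_2\}$, $\{a_1,a_3\}$. By Lemma 1.5 the conjecture is false.

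Suppose $k\ge3$ and $m=1$. Now $F=D\times F^\circ$, and $F^\circ$ is semisimple and simply connected. Every central extension of $D_y\times F^\circ$ comes from $D_y$, so
$$J_c\cong K_D(\Lambda_u\otimes\Lambda_u^{op})\otimes R(F^\circ).$$
The simple modules of each $Cl_M$ form one $D$-orbit, and extension classes of subgroups of $D$ have order at most 2. By Theorem 2.4 and 1.2(c), $\Lambda_u$ is Morita equivalent over $D$ to a product $\prod_jCl_{M_j}$.

Write $x_Sx_T=\beta(S,T)x_{S+T}$. Representations of $D$ are $\mathcal P$-graded spaces. Twisting their tensor product by the cocycle $\beta^{-1}$ gives a monoidal autoequivalence of this category (compare [AM]). It takes $Cl_M$ to the commutative group algebra $\mathbb C[M]$, and it identifies the corresponding categories of bimodules. Hence
$$J_c\cong K_F(Y\times Y),\qquad Y=\bigsqcup_j\operatorname{Spec}\mathbb C[M_j],$$
and the conjecture is true.

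It remains to show that (1) fails in this case. Number $\Omega$ as $1,\dots,k$ by decreasing block size, and put $t=d_{\{2\}}$.

The representations of the component group occurring in $H_*(\mathcal B_u)$ are those of the Springer correspondence [L2, 24.8]. The character $\chi_{\{1,3\}}$ is not among them, since it changes the defect of the symbol of $u$ by $\pm4$ [L1, §12].

On the other hand, $\mathcal B_u^t$ is a disjoint union of copies of the Springer fibre of $u$ in $Z_G(t)$. In one factor of $Z_G(t)$ the blocks 1 and 3 form an interval. So $\chi_{\{1,3\}}$ occurs in $H_*(\mathcal B_u^t)$, by 2.6(b).

Since $t$ is central in $F$, the module $\mathbb C[Y^t]$ embeds in $\mathbb C[Y]$ for every $F$-set $Y$. So (1) cannot hold for both $t$ and $1$.

**3.2. Spin groups: the true cases.** Let $\varepsilon$ generate the kernel of $F\to\bar F$. The space $U$ is the zero weight space of $h$ in $V$, and the lowest $h$-weight space of the spin module of $V$ is the spin module of $U$. So for $k>0$, the group $F$ acts linearly on the spin or half-spin modules $\Sigma$ of $U$, with $\varepsilon$ acting as $-1$. In particular, lifts of $d_S,d_T\in D$ commute in $F$ exactly when $|S\cap T|$ is even.

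For $M\subset\mathcal P_{ev}$ put $M'=M^\perp\cap\mathcal P_{ev}$.

(a) *If $M$ is admissible and $M$ or $M'$ is isotropic, then $Cl_M$ is linear over $F$.*

If $M$ is isotropic, then $Cl_M$ is commutative. Suppose $M'$ is isotropic. The centralizer of $Cl_M$ in $\operatorname{End}\Sigma$ is the image of $Cl_{M'}$, so it is commutative. Each simple $Cl_M$-module therefore occurs exactly once in some $\Sigma$, and its stabilizer acts linearly on this copy.

We check the hypothesis of (a) for all admissible even $M$ in the cases not listed in Theorem A(b).

- Let $k\le4$. The form $\theta$ has rank at most 2 on $\mathcal P_{ev}$. If $M$ is not isotropic, then $M'$ lies in the radical.
- Let $k-m\le1$, or let $k$ be even and $k-m=2$. Take a summand $U_i$ of dimension $m$. One of $M,M'$ lies in $N_i^\perp\cap\mathcal P_{ev}$. This space is isotropic, since it has dimension at most 1 or is spanned by $\Omega_i$ and $\Omega$.
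- Let there be three summands, each of dimension 2. Their bases span an isotropic space $\mathcal N$. If $M\not\subset\mathcal N$, some member of $M$ meets two of the bases, say $\Omega_i$ and $\Omega_j$, in one element each. Admissibility gives $\Omega_i,\Omega_j\in M$, and hence $M'\subset\mathcal N$.

By Theorem 2.4 and 1.2(b), $\Lambda_u$ is linear in all these cases.

**3.3. Spin groups: the false cases.** In the cases of Theorem A(b), one of the following holds.

(i) Some interval has odd dimension between $3$ and $k-2$.

(ii) All summands have even dimension, and some interval has dimension between $4$ and $k-4$.

To see this, call the partial sums of the dimensions of the summands, other than $0$ and $k$, the *cuts*. Assume that $k\ge5$ and that (i) and (ii) both fail.

If $k$ is odd, every cut is $1$ or $k-1$, and these do not both occur. So $k-m\le1$.

If $k$ is even and there is an odd cut, the set of cuts lies in $\{1,2\}$, $\{k-2,k-1\}$ or $\{1,k-1\}$. So $k-m\le2$.

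If $k$ and all cuts are even, the cuts lie in $\{2,k-2\}$, and both occur only when $k=6$. So $k-m\le2$, or the dimensions are $2,2,2$.

None of these cases is listed in Theorem A(b), which proves the assertion.

*Case (ii).* Choose distinct $a_1,a_2,a_3\in\Omega_I$ and $b_1,b_2,b_3\in\Omega\setminus\Omega_I$, with $a_1,a_2$ in one summand and $b_1,b_2$ in one summand. The sign changes on $\{a_1,a_2,b_1,b_2\}$ and $\{a_1,a_3,b_1,b_3\}$ lift to commuting elements $s\in F^\circ$ and $t\in F$. By 2.6(a) and Lemma 1.5, the conjecture is false.

*Case (i).* Let $E_1$ be the simple module of $Cl_0(U_I)$, and let $\psi$ be its class as a projective representation of $F$.

This class is nontrivial. Indeed, take distinct $a_1,a_2\in\Omega_I$ and $b_1,b_2\in\Omega\setminus\Omega_I$. The sign changes on $\{a_1,a_2,b_1,b_2\}$ and $\{a_1,b_1\}$ have commuting lifts in $F$. They act on $Cl_0(U_I)$ by conjugation with the anticommuting elements $a_1a_2$ and $a_1x_{\Omega_I}$.

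Both $F/F^\circ$ and $\pi_1([F^\circ,F^\circ])$ are 2-groups. So by 1.2(a) all extension classes of $F$ have order a power of 2. Proposition 2.5 and 1.2(c) now give a fixed point $y_1\in Y_u$ of class $\psi$.

Let $e_0,e_1$ be the summands of the unit of $J_c$ belonging to $y_0,y_1$. Then $e_jJ_ce_j\cong R(F)$ for $j=0,1$. The basis elements $x$ of $e_1J_ce_0$ are the irreducible projective representations $E$ of $F$ of class $\psi^{\pm1}$. Both $xx^\vee$ and $x^\vee x$ equal $\operatorname{End}E$.

Write $\Sigma=E_1\otimes E_2$, so that $E_2^*$ also has class $\psi$. The $D$-module $\operatorname{End}\Sigma$ is multiplicity free, and its subalgebras $\operatorname{End}E_1$ and $\operatorname{End}E_2$ meet in the scalars. Hence $E_1$ and $E_2^*$ are irreducible, and we obtain the following.

(a) *The unit is the only constituent common to all the products $xx^\vee$, for $x$ a basis element of $e_1J_ce_0$. The same holds for the products $x^\vee x$.*

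Suppose that $J_c\cong K_F(Y\times Y)$. Let $O_j=F/H_j$ be the orbit corresponding to $e_j$, so that $K_F(O_j\times O_j)\cong R(F)$.

(b) *The subgroups $H_0$ and $H_1$ are normal in $F$.*

Since $F/F^\circ\langle\varepsilon\rangle$ is abelian, it suffices to show $\varepsilon\in H_j$. Suppose not. Then $\varepsilon\notin F^\circ$, so $m=1$ and $F=\tilde D\times F^\circ$, where $\tilde D$ is the preimage of $D$. Restricting to the basis elements that lie in based subrings of finite rank gives
$$K_{\tilde D}(O_j\times O_j)\cong R(\tilde D).$$
This isomorphism preserves Frobenius–Perron dimensions, which are row sums on the left and degrees on the right.

The commutator subgroup of $\tilde D$ is $\langle\varepsilon\rangle$. So $H_j\cap\tilde D$ is abelian and meets each of its conjugates in a subgroup of index at most 2. Thus all row sums are at most 2. But $\Sigma$ is an irreducible $\tilde D$-module of degree at least 4, because $k\ge5$. This contradiction proves (b).

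Now let $x$ be any irreducible bundle on $O_1\times O_0$. By (b), the fibre of $xx^\vee$ at a diagonal point is $\operatorname{Ind}_{H_0\cap H_1}^{H_1}\operatorname{End}\xi$, for some irreducible representation $\xi$ of $H_0\cap H_1$. This fibre contains $\mathbb C[H_1/H_0\cap H_1]$, whatever $x$ is. So (a) forces $H_1\subset H_0$, and symmetrically $H_0\subset H_1$.

Thus $O_0\cong O_1$, and some $x$ satisfies $xx^\vee=e_1$. The corresponding $E$ has dimension 1, contradicting $\psi\ne1$.

Theorems A and B are now proved for symplectic and spin groups.

## 4. The based rings of two-sided cells, II: the remaining groups

Let $G$ be exceptional or of type $A$. The group $\bar A=F/ZF^\circ$ is $1$, $S_2$ or $S_3$, except that it is $S_4$ for the class $F_4(a_3)$ and $S_5$ for $E_8(a_7)$ [C, 13.1]. We exclude these two classes until 4.5.

**4.1. Subgroups of maximal rank.** Let $M\subset G$ be a connected reductive subgroup of maximal rank. Let $\delta(M)$ be the least number of generators of the component group of $Z(M)/Z$. This group is dual to the torsion subgroup of $\mathbb Z\Phi_G/\mathbb Z\Phi_M$.

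The centralizer $L$ of a semisimple element is connected, and it is given by a proper subdiagram of the extended Dynkin diagram. Hence $\delta(L)\le1$, and $L$ has at most one simple factor not of type $A$.

The table lists all $M$ with $\delta(M)=2$, together with the classes of $G$ that are distinguished in $M$. There are no such $M$ in types $A$, $G_2$ and $E_6$. The table is read from Dynkin's lists of regular subalgebras and of their three-dimensional subalgebras [Dy].

| $G$ | $M$ | classes |
|---|---|---|
| $F_4$ | $3A_1$ (long roots) | $A_1+\tilde A_1$ |
| $F_4$ | $D_4$ | $B_3,\ F_4(a_3)$ |
| $F_4$ | $B_2+2A_1$ | $F_4(a_3)$ |
| $E_7,E_8$ | $6A_1$ | $A_2+2A_1$ |
| $E_7,E_8$ | $D_4+3A_1$ | $D_5(a_1)+A_1,\ A_3+A_2+A_1$ |
| $E_8$ | $A_3+4A_1$ | $A_3+A_2$ |
| $E_8$ | $2A_3+2A_1$ | $A_4+2A_1$ |
| $E_8$ | $4A_2$ | $D_4(a_1)+A_2$ |
| $E_8$ | $2D_4$ | $A_6,\ A_4+A_2,\ E_8(a_7)$ |
| $E_8$ | $D_6+2A_1$ | $D_7(a_1),\ D_5+A_2,\ E_8(a_7)$ |

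Most entries can be checked by writing $2A_1=D_2$ and $A_3=D_3$ and joining partitions. For example, the regular class of $2D_4$ is $(7,7,1,1)$ in $D_8$, which is $A_6$. Apart from the two excluded classes, the last column is the list in Theorem A(c).

**Lemma 4.2.** *Let $H=F_y$. If $\langle s,t\rangle_y=1$ for all commuting semisimple $s,t\in H$, then $\psi_y=1$.*

**Proof.** The Sylow subgroups of $\bar A$ are cyclic. By 1.2(a) we may assume that $H/ZF^\circ$ is cyclic. Let $E$ be the central extension of $H$. The preimage of $Z$ is central in $E$, and together with $E^\circ$ and one further element $\tau$ it generates $E$.

Let $E'=[E^\circ,E^\circ]$, let $T$ be a maximal torus of $E^\circ$, and let $T'=T\cap E'$. Multiplying $\tau$ by an element of $E^\circ$, we may assume that it normalizes $T$ and acts on $T'$ as a twisted Coxeter element. Such an element has no eigenvalue 1 on $\operatorname{Lie}T'$ [Spr, §7], so $[\tau,T']=T'$. Also $\tau$ is semisimple, since a power of it lies in $T$.

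We have $[E,E]=E'\,[\tau,Z(E^\circ)^\circ]$. Let $z\in\mathbb C^*\cap[E,E]$. In such a factorization of $z$, the factor in $E'$ is central in $E^\circ$, so it lies in $T'$. Hence $z=[\tau,x]$ for some $x\in T$. The images of $\tau$ and $x$ commute in $H$, so $z=1$ by hypothesis.

Thus $\mathbb C^*$ embeds in the diagonalizable group $E/[E,E]$. Its identity character therefore extends to $E$, and this splits the extension. ∎

**Proposition 4.3.** *If $u$ is not distinguished in any $M$ with $\delta(M)=2$, then $\Lambda_u$ is linear.*

**Proof.** Let $s,t\in F_y$ be commuting semisimple elements, and let $S$ be a maximal torus of $Z_F(s,t)$. The group $L=Z_G(t,S)$ is the centralizer of a single generic element of $tS$. Put $M=Z_L(s)^\circ$. Then $u$ is distinguished in $M$, and $s,t\in Z(M)\subset F$, and $Z(M)^\circ=S$.

In particular $M$ and $L$ have the same semisimple rank. Each simple factor of $L$ contributes a cyclic group to $\mathbb Z\Phi_L/\mathbb Z\Phi_M$, and this contribution is trivial in type $A$. So $\mathbb Z\Phi_L/\mathbb Z\Phi_M$ is cyclic, and $\delta(M)\le2$. By hypothesis, $\delta(M)\le1$.

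Therefore $Z(M)=ZC$, where $C\supset S$ and $C/S$ is cyclic. The elements $s,t$ lie in $Z(C\cap F_y)$, the product of $Z$ with $C\cap F_y$. The group $C\cap F_y$ is topologically cyclic, so its preimage in the central extension is abelian. The preimage of $Z$ is central. Hence $\langle s,t\rangle_y=1$, and Lemma 4.2 applies. ∎

**Proposition 4.4.** *If $u$ is distinguished in some $M$ with $\delta(M)=2$, then the conjecture is false for $c$.*

**Proof.** We first note the following fact.

(a) *In an adjoint group, the component group of the centralizer of a unipotent element acts faithfully on the homology of its Springer fibre.*

In type $A$ the component group is trivial. In the other classical types, the determinants of the even-dimensional intervals generate its character group, and 2.6(b) applies. In exceptional types all its irreducible representations occur, except the sign representation for $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$ [C, 13.3].

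Choose the $\mathfrak{sl}_2$-triple in $\operatorname{Lie}M$, so that $Z(M)\subset F$. Choose $s,t$ generating $Z(M)$ topologically modulo $Z$. Then $M=Z_G(s,t)^\circ$. The images of $s,t$ in $\bar A$ commute, so they generate a cyclic group. Changing generators by the Euclidean algorithm, and multiplying by an element of $Z$, we may assume $s\in F^\circ$.

Put $L=Z_G(t)$. We claim that $s\notin Z(L)Z_F(t)^\circ$. Otherwise $s\in Z(L)S$ for a torus $S\subset Z_F(t)$. This torus commutes with $s$, $t$ and $u$. Since $u$ is distinguished in $M$, it lies in $Z(M)^\circ$. Then $Z(M)=Z(L)Z(M)^\circ$, so $\delta(M)\le\delta(L)\le1$, a contradiction.

By the claim and (a), applied to $L/Z(L)$, the element $s$ acts nontrivially on $H_*(\mathcal B_u^t)$. It fixes $Y_u$ pointwise, so 1.4(d) gives a point $y\in Y_u^t$ with $\langle s,t\rangle_y\ne1$. Now apply Lemma 1.5. ∎

**4.5. The classes $F_4(a_3)$ and $E_8(a_7)$.** Here $F$ is $S_4$ or $S_5$. We show that $\Lambda_u$ is linear.

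Let $t\in F$ be a double transposition. Its centralizer $\Delta$ in $F$ is dihedral of order 8. The group $Z_G(t)$ has type $B_4$ or $D_8$, and in it $u$ has Jordan type $(5,3,1)$ or $(7,5,3,1)$ respectively [So]. Number these blocks in decreasing order.

The three involutions of $\Delta/\langle t\rangle$ are $d_{\{1,2\}}$, $d_{\{2,3\}}$ and $d_{\{1,3\}}$. Their $(-1)$-eigenspaces in the orthogonal representation have dimensions $8,4,6$ in the first case and $12,8,10$ in the second. So $d_{\{1,3\}}$ is the one that lifts to elements of order 4. Consequently $\kappa=\chi_{\{1,3\}}$ is the character of $\Delta$ whose kernel is cyclic of order 4.

Each of these two classes supports a cuspidal local system for the special orthogonal group, with trivial central character [L1, §13]. The corresponding character does not occur in the homology of the Springer fibre. The other three characters of $\Delta/\langle t\rangle$ do occur, by 2.6(b). Hence:

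(a) *The character $\kappa$ does not occur in $H_*(\mathcal B_u^t)$.*

Suppose that $\psi_y\ne1$ for some $y$. The Sylow subgroups of $F_y$ for odd primes are cyclic. By 1.2(a), $\psi_y$ is therefore nontrivial on a Sylow 2-subgroup $P$ of $F_y$. Then $P$ is a four-group or is dihedral of order 8. In either case we can choose the double transposition $t\in P$ so that $P\subset\Delta$. It follows that $\Delta_y=P$.

The group $P$ has a unique nontrivial extension class. If $P$ is a four-group, $\langle\cdot,t\rangle_y$ is the nontrivial character of $P/\langle t\rangle$. If $P=\Delta$, the class is represented by the dihedral group of order 16, and $\langle\cdot,t\rangle_y$ has cyclic kernel of order 4. In both cases $\langle\cdot,t\rangle_y=\kappa|_P$.

By 1.4(d) and Frobenius reciprocity, $\kappa$ occurs in $H_*(\mathcal B_u^t)$. This contradicts (a), so $\Lambda_u$ is linear.

Together with Propositions 4.3 and 4.4 and the table in 4.1, this completes the proof of Theorems A and B. ∎
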